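# Hyperbolicity of the Zero Dispersion KdV Limit for Arbitrary Bounded Initial Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the zero dispersion limit of the KdV equation exists for every bounded measurable initial datum and has finite speed of propagation. No decay, periodicity or smoothness is required. If $a\le u_0\le b$, the limit at $(x,t)$ is determined by the datum on $[x+6at,\;x+(12b-6a)t]$, and both endpoints are sharp. The limit is given by the scalar Riemann–Hilbert problem which El, Krylov and Venakides obtained by assuming hyperbolicity, and we show that this problem is uniquely solvable. The main step is an estimate of the phase of the Weyl solutions which depends only on the supremum of the datum.

## 1. Introduction

We consider the problem
$$u_t-6uu_x+\epsilon^2u_{xxx}=0,\qquad u(x,0)=u_0(x),\tag{1}$$
as $\epsilon\to0$. After the dispersionless solution breaks, oscillations of wavelength $O(\epsilon)$ appear, and only a weak limit can be expected. Gurevich and Pitaevskii [2] modelled the oscillations by Whitham's equations, whose multiphase form is due to Flaschka, Forest and McLaughlin [3]. Lax and Levermore [4] computed the weak limit for a decaying well, and Venakides [5] studied decaying bumps and periodic data. Levermore [6] examined the hyperbolic structure of the limit equations. Deift, Venakides and Zhou [7] reduced the one-bump problem to a scalar Riemann–Hilbert (RH) problem.

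El, Krylov and Venakides [1] extended this RH problem to non-decaying, non-analytic data with infinitely many humps. Their construction rests on an explicit assumption: the limit propagates with finite speed for general data. The assumption is delicate. For $\epsilon>0$ the group velocity is unbounded, and a non-decaying datum carries infinite energy, so waves from arbitrarily distant regions can reach a given point.

The most general convergence result known to us is due to Quastel and Rodriguez [8, Theorem 1.6]. They find the weak limits of $u$ and $u^2$ for all $u_0\in L^2(\mathbb R)$, and for bounded compactly supported data they give spectral formulas. That theorem does not cover non-decaying data and makes no statement about the domain of dependence. Existence for non-decaying data at fixed $\epsilon$ is studied in [9, 10]; we do not use it.

In this work we prove the assumption of [1] for every $u_0\in L^\infty(\mathbb R)$. Our results are as follows.

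- For any uniformly bounded smooth approximation of $u_0$, the solutions converge in $L^1_tH^{-1}_{x,\rm loc}$. The limit does not depend on how, or how far away, the datum is cut off (Theorem 4).
- If $a\le u_0\le b$, the domain of dependence of $(x,t)$ is $[x+6at,\;x+(12b-6a)t]$ (Theorem 1), and it cannot be reduced (Example 1).
- The limit is given by the RH problem of [1], in a form that makes sense for measurable data (Theorem 2).
- In this class, convergence at an individual time can fail, and the limit of $u^2$ is not determined by $u_0$ (Example 2).

The last item shows that the theory for decaying data does not carry over verbatim. We do not prove that the number of phases is finite, and we do not treat unbounded data.

Several tools are borrowed. The reciprocal of the diagonal Green's function is used as a conserved density by Johnson and Moser [11] and by Killip and Vişan [12]. Subharmonicity in the spectral parameter is familiar from Lyapunov exponents [13]. Our uniqueness argument is in the spirit of Kruzhkov's comparison with reference solutions [14], and Sec. 5.3 uses a version of Kato's smoothing identity [15]. The main new ingredient is Theorem 3, which takes the place of the global conservation laws available for decaying or periodic data.

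## 2. Summary of the Weyl Function Formalism for Non-Decaying Solutions

A real solution of (1) on $\mathbb R\times[0,T]$ is called *admissible* if it is smooth and is bounded together with all its $x$-derivatives. These bounds may depend on $\epsilon$ in any way. Smooth compactly supported data and smooth periodic data give admissible solutions for every $T$ [16].

Equation (1) is preserved by the transformations
$$u\mapsto u(x+6ct,t)+c,\qquad (u,\epsilon^2)\mapsto(\theta u(x,\theta t),\ \theta\epsilon^2),\quad\theta>0.\tag{2}$$
Hence for bounded data we may assume
$$0\le u_0\le\delta,\tag{3}$$
where $\delta\le1/2$ is an absolute constant to be fixed in Sec. 4. In this section, in Sec. 4 and in the appendices, we assume (3) and $C$ denotes absolute constants.

We write $\lambda=-\kappa^2$ with $\kappa=s+ik$ in $\Pi=\{s>0\}$. This half-plane corresponds to $\mathbb C\setminus[0,\infty)$, and we identify functions of $\lambda$ with functions of $\kappa$. Real values of $\lambda$ are denoted by $E$. Put
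$$\langle\kappa\rangle=1+|\kappa|,\qquad \Lambda(\kappa)=\log\big(\langle\kappa\rangle^2/s\big)>1 .$$

The Lax pair is
$$-\epsilon^2\psi_{xx}+u\psi=\lambda\psi,\qquad \psi_t=(2u+4\lambda)\psi_x-u_x\psi.\tag{4}$$
For $\kappa\in\Pi$, let $\psi_\pm$ solve (4) and decay as $x\to\pm\infty$ at $t=0$. Normalize them by $\epsilon(\psi_+\partial_x\psi_--\psi_-\partial_x\psi_+)=1$.

The time equation is an ODE for $(\psi,\epsilon\psi_x)$ with a trace-free matrix that is bounded uniformly in $x$. So the normalization and the exponential decay of the Green's kernel persist. Thus $\psi_\pm$ are the Weyl solutions at every time, and the spectrum stays in $[0,\infty)$. Define
$$M_\pm=\mp\epsilon\frac{\partial_x\psi_\pm}{\psi_\pm},\qquad g=\psi_-\psi_+,\qquad \rho=\frac{M_-+M_+}{2}=\frac1{2g},\qquad\beta=\frac{M_--M_+}2 .$$

We use the following standard facts (see [17] for the Weyl theory). Here $p=(x,t)$, and $g(p,1)$ is the value at $\kappa=1$.

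**(a)** $g(p,\kappa)=\int_{[0,\infty)}(E+\kappa^2)^{-1}d\mu_p(E)$ with $\mu_p\ge0$. Hence $\kappa g$ and $\rho/\kappa$ have positive real part in $\Pi$, and the Schwarz–Pick inequality gives
$$\big|\log|g(p,\kappa)/g(p,1)|\big|\le2\Lambda.\tag{5}$$

**(b)** $\mp\epsilon\,\partial_xM_\pm+M_\pm^2=u+\kappa^2$. For real $\kappa>0$, both $M_\pm$ increase with $\kappa$, and at $t=0$ they lie in $[\kappa,\sqrt{\kappa^2+\delta}\,]$.

**(c)** Iteration of the Riccati equations in (b) gives $M_\pm=\kappa+O(1/s)$ for $s\ge s_0$. It also gives $M_\pm=\kappa+u/(2\kappa)+O(\kappa^{-2})$ as $\kappa\to+\infty$. These bounds are uniform in $p$, but $s_0$ and the constants depend on the solution.

By (4), the form $\rho\,dx+(2u+4\lambda)\rho\,dt$ is the differential of $\frac\epsilon2\log(\psi_-/\psi_+)$. We define the *phase*
$$h(p)=h(p;\kappa)=\operatorname{Re}\int_{(0,0)}^{p}\big(\rho\,dx+(2u+4\lambda)\rho\,dt\big).$$
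It is harmonic in $\Pi$ and even in $k$. For any two points $p,q$,
$$\epsilon\log|\psi_-(p)\psi_+(q)|=h(p)-h(q)+\tfrac\epsilon2\log|g(p)g(q)|.\tag{6}$$

**Lemma 1 (Subharmonicity).** For any $p,q\in\mathbb R\times[0,T]$ there is a function $S_{pq}\ge0$, subharmonic in the whole $\lambda$-plane, such that
$$\big|S_{pq}-(h(p)-h(q))_+\big|\le C\epsilon\Lambda\quad\text{in }\Pi .$$

**Lemma 2 (Initial line).** For each interval $I=[y_1,y_2]$ there is a measure $\nu_I\ge0$ on $\mathbb R$ with $\int(1+r^2)\,d\nu_I(r)\le C\delta|I|$ such that
$$\big|h(y_2,0)-h(y_1,0)-|I|s-P\nu_I\big|\le C\epsilon\Lambda,\qquad P\nu(\kappa)=\frac1\pi\int\frac{s\,d\nu(r)}{s^2+(k-r)^2}.$$

The proofs are given in Appendices 1 and 2.

We also need the Fefferman–Stein mean value inequality [18]. If $S\ge0$ is subharmonic near a closed disc $B$ with center $\kappa_0$, then
$$S(\kappa_0)^{1/3}\le\frac{C}{|B|}\int_BS^{1/3}.\tag{7}$$

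## 3. The Limit Problem. Identification with the Riemann–Hilbert Problem

### 3.1 General Formulation

Let $u_0$ be measurable with $a\le u_0\le b$. Square roots have nonnegative real part. Put
$$\tau_y(\lambda)=\int_0^y\operatorname{Re}\sqrt{u_0(y')-\lambda}\;dy',\qquad n_y(E)=\int_0^y\big(E-u_0(y')\big)_+^{-1/2}dy',$$
$$\Phi(x,t;\lambda)=\operatorname{Re}\,(x\kappa-4t\kappa^3).$$
The subscript $y$ is a label, and $v_+^{-1/2}=0$ for $v\le0$. Both $\tau_y$ and $n_y$ are nondecreasing in $y$. Their relation to the Laplacian in the $\lambda$-plane is
$$\Delta\tau_y=n_y(E)\,dE,\qquad\Delta\Phi=(x+12tE)\,E_+^{-1/2}dE,\tag{8}$$
where the right-hand sides are measures on the real axis.

**Problem $\mathcal P(x,t)$.** Find a continuous function $H=H(x,t;\cdot):\mathbb C\to\mathbb R$ such that

- **(P1)** $\inf_y\tau_y(\lambda)\le H(\lambda)\le\sup_y\tau_y(\lambda)$ for every $\lambda$;
- **(P2)** $|H-\tau_y|$ is subharmonic in $\mathbb C$ for every $y\in\mathbb R$;
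- **(P3)** $H=\Phi(x,t;\cdot)+o(|\lambda|^{1/2})$ as $\lambda\to\infty$.

The function $\tau_x$ solves $\mathcal P(x,0)$. Existence for $t>0$ is proved in Sec. 5.2, which uses only the uniqueness assertion of this section. From $H$ we define
$$U(x,t)=\lim_{\kappa\to+\infty}2\kappa\,(H-\Phi),\qquad\bar u=\partial_xU.\tag{9}$$
The limit exists by (10) below.

The transformations (2) send solutions of $\mathcal P$ to solutions, by
$$\tilde H(x,t;\lambda+c)=H(x+6ct,t;\lambda),\qquad \tilde H(x,t;\theta\lambda)=\theta^{1/2}H(x,\theta t;\lambda).$$
The corresponding functions $\tilde U$ are $U(x+6ct,t)+cx+3c^2t$ and $\theta U(x,\theta t)$. So $\bar u$ transforms like $u$, and **we take $a=0$ in the proofs of this section.**

By (P1), $H=0$ on $[b,\infty)$. If $\lambda\notin[0,\infty)$, then $\tau_y(\lambda)\to\pm\infty$ as $y\to\pm\infty$. Applying (P2) with a large negative and a large positive $y$ shows that $H$ is harmonic off $[0,\infty)$.

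### 3.2 Comparison and the Domain of Dependence

**Lemma 3 (Maximum principle).** Let $f$ be continuous in $\mathbb C$, harmonic off $[0,\infty)$, zero on $[b,\infty)$, and $o(|\lambda|^{1/2})$ at infinity. Then in $\Pi$ it is the Poisson integral of its boundary values. If also $f$ is subharmonic near every point of $[0,b)$ at which $f>0$, then $f\le0$.

**Proof.** The first assertion is the Phragmén–Lindelöf theorem in $\Pi$. It implies that $f\to0$ at infinity. If $\sup f>0$, the set of maximum points is nonempty and compact. It is also open, by the strong maximum principle. This is impossible. Q.E.D.

In particular, for real $\kappa>0$,
$$H-\Phi=\frac1\pi\int_0^b\frac{\kappa\,H(x,t;E)}{\kappa^2+E}\frac{dE}{\sqrt E},\qquad U=\frac2\pi\int_0^bH(x,t;E)\frac{dE}{\sqrt E}.\tag{10}$$

**Lemma 4 (Comparison).** Let $H_j$ solve $\mathcal P(x_j,t_j)$ for $j=1,2$, with the same datum. Then $H_1-H_2$ is subharmonic near every point where it is positive. If $x_1\le x_2$ and $x_1+12bt_1\le x_2+12bt_2$, then
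$$H_1-\Phi(x_1,t_1)\le H_2-\Phi(x_2,t_2)\quad\text{in }\mathbb C.\tag{11}$$

**Proof.** Suppose $H_1(\lambda_0)>H_2(\lambda_0)$. By (P1) and continuity in $y$, there is a $y$ with $H_2<\tau_y<H_1$ at $\lambda_0$, and hence near $\lambda_0$. There
$$H_1-H_2=|H_1-\tau_y|+|H_2-\tau_y|,$$
which is subharmonic.

By (8), $\Phi(x_2,t_2)-\Phi(x_1,t_1)$ is subharmonic near $[0,b)$, and it vanishes on $[0,\infty)$. So Lemma 3 applies to the left side of (11) minus the right side. Q.E.D.

**Theorem 1 (Hyperbolicity).** Let $a\le u_0\le b$, and put
$$I(x,t)=[\,x+6at,\ x+(12b-6a)t\,].$$

(i) Problem $\mathcal P(x,t)$ has at most one solution.

(ii) For $E\in[a,b]$, the function $H$ is Lipschitz in $(x,t)$, and almost everywhere
$$0\le\partial_xH\le\sqrt{b-E},\qquad 6a\,\partial_xH\le\partial_tH\le(12b-6a)\,\partial_xH .$$

(iii) We have $a\le\bar u\le b$ and
$$\bar u(x,t)=a+\frac2\pi\,\partial_x\int_a^b\frac{H(x,t;E)}{\sqrt{E-a}}\,dE.\tag{12}$$

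(iv) If two data with values in $[a,b]$ agree a.e. on an open interval $J$, then for each $t\ge0$ the two functions $\bar u(\cdot,t)$ agree a.e. on $\{x:I(x,t)\subset J\}$.

**Proof.** (i) Apply (11) with $(x_1,t_1)=(x_2,t_2)$.

(ii) By (11), on $[0,b]$ the function $H$ is nondecreasing in $x$, and for $t_1\le t_2$
$$H(x,t_1)\le H(x,t_2)\le H\big(x+12b(t_2-t_1),t_1\big).\tag{13}$$
For $x_1<x_2$ put
$$f=H(x_2,t)-H(x_1,t)-(x_2-x_1)\operatorname{Re}\sqrt{b-\lambda}.$$
At a point of $[0,b)$ where $f>0$ we have $H(x_2,t)>H(x_1,t)$, and the square root term is harmonic nearby. Lemmas 4 and 3 give $f\le0$. Together with (13), this proves (ii).

(iii) This follows from (10), from (ii), and from $\frac2\pi\int_0^b\sqrt{(b-E)/E}\,dE=b$.

(iv) Mark the objects belonging to the second datum by a tilde, and let $I(x,t)\subset J$. For $y\in I(x,t)$ we have $\tau_y-\tau_x=\tilde\tau_y-\tilde\tau_x$. Put
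$$f=(H-\tau_x)-(\tilde H-\tilde\tau_x).$$
By (13) with $t_1=0$, at each $E\in[0,b)$ both brackets lie between $0$ and $\tau_{x+12bt}-\tau_x$.

If $f(E)>0$, we can therefore choose $y\in I(x,t)$ with $\tau_y-\tau_x$ strictly between the two brackets. Near $E$ the function $f=|H-\tau_y|+|\tilde H-\tilde\tau_y|$ is then subharmonic. By Lemma 3 and symmetry, $f\equiv0$.

Hence $U(x,t)-\int_0^xu_0$ is the same for both data. Since $x\in J$, differentiation in $x$ gives (iv). Q.E.D.

### 3.3 Identification

**Theorem 2 (Identification).** The solution of $\mathcal P(x,t)$ has the following properties.

- **(R1)** $H$ is continuous, harmonic off $[a,\infty)$ and zero on $[b,\infty)$, and it satisfies (P3).
- **(R2)** $\Delta H=n(E)\,dE$ with $n\in L^1_{\rm loc}(\mathbb R)$.
- **(R3)** For a.e. $E\in(a,b)$ there is $Y=Y(E)\in I(x,t)$ such that
$$H(E)=\int_0^Y(u_0-E)_+^{1/2}dy,\qquad n(E)=\int_0^Y(E-u_0)_+^{-1/2}dy.\tag{14}$$

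Conversely, a function satisfying (R1)–(R3), with any bounded interval in place of $I(x,t)$, solves $\mathcal P(x,t)$.

**Proof.** We have already proved (R1). The functions $(H-\tau_y)_\pm$ are continuous and are subharmonic where positive, so they are subharmonic. Hence $\Delta H$ is a measure without atoms. By reflection, it has a smooth density on $(b,\infty)$.

Inequality (11) gives
$$H-\tau_x\ge4ts(3k^2-s^2),\qquad\tau_{x+12bt}-H\ge4ts(3b+s^2-3k^2).$$
Both right sides are nonnegative in a complex neighborhood of $(0,b)$. By (P2), both left sides are subharmonic there. So $n_x\,dE\le\Delta H\le n_{x+12bt}\,dE$ on $(0,b)$, and (R2) follows.

By Tonelli's theorem, for a.e. $E$ the function $y\mapsto n_y(E)$ is finite and continuous. Applying (P2) for rational $y$ and using this continuity, we get for a.e. $E$
$$(H-\tau_y)(n-n_y)\ge0\quad\text{for all }y.$$
By the intermediate value theorem there is $Y\in I(x,t)$ with $\tau_Y+n_Y=H+n$. Taking $y=Y$ in the last inequality gives (14).

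Conversely, (14) with bounded $Y$ gives (P1), by continuity in $E$. At real points where $H>\tau_y$ we have $Y>y$, and so $n\ge n_y$ a.e. The opposite inequality holds where $H<\tau_y$. This gives (P2). Q.E.D.

For a datum with isolated humps, the curve $Y\mapsto(\tau_Y(E),\frac12n_Y(E))$ is a staircase. While $Y$ crosses a hump, the second coordinate is constant and the first runs between two consecutive tunnelling integrals. While $Y$ crosses a well, the roles are exchanged.

The statement that $(H,\frac12n)$ lies on this staircase is the system of equalities and inequalities of [1, Sec. 6.2], with the inequalities non-strict. In the notation used there, our $H$ and $\frac12n$ are $(H_+-H_-)/2i$ and $(H'_++H'_-)/2+\alpha_0'$.

## 4. An Estimate of the Phase Independent of the Behavior at Infinity

We return to $\epsilon>0$. Fix $(x,t)$ and put
$$D(\kappa)=h(x,t)-h(x,0)+4t\operatorname{Re}\kappa^3 .$$

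**Theorem 3 (Uniform estimate).** There are absolute constants $\delta\in(0,1/2]$ and $C$ such that the following holds for every $\epsilon>0$, every admissible solution satisfying (3), and every $(x,t)$. In $\Pi$,
$$|D(\kappa)|\le C(t+\epsilon)\,\langle\kappa\rangle^{5/3}/s.\tag{15}$$
Moreover, if $K\ge1$, $\sigma>0$ and $Y=48tK^2+\sigma$, then for $\kappa\in\Pi$ with $|\kappa|\le K$,
$$h(x-Y,0)-\mathcal R\le h(x,t)\le h(x+Y,0)+\mathcal R,\tag{16}$$
where
$$\mathcal R=CK(t+\epsilon)^{4/3}\sigma^{-1/3}+C\epsilon(\Lambda+\log2K).$$

Inequality (16) is a light cone with speed of order $K^2$ at spectral scale $K$. The proof is a bootstrap: a bound for $D$ gives (16), and (16) gives a better bound for $D$.

**Proof.** *Step 1: a qualitative bound.* We have
$$D=\operatorname{Re}\int_0^t\big[(2u-4\kappa^2)\rho+4\kappa^3\big]dt'.$$
By (c), $D=O(\langle\kappa\rangle^2/s)$ for $s\ge s_0$, and $D=O(1)$ as $\kappa\to+\infty$.

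For $s\le s_0$, apply the Schwarz–Pick inequality to $\rho/\kappa$ at the points $s+ik$ and $s_0+ik$. This gives $\rho/\kappa=O(1/s)$, and so $D=O(\langle\kappa\rangle^3/s)$. Therefore
$$N:=t+\epsilon+\sup_\Pi\frac{s^2|D|}{\langle\kappa\rangle^3}<\infty .$$
The constants in this step depend on the solution, and they are not used again.

*Step 2: a light cone in terms of $N$.* Let $p=(x,t)$ and $q=(x+Y,0)$. For $|\kappa|\le2K$ we have $|4t\operatorname{Re}\kappa^3|\le48tK^2s$ and $\langle\kappa\rangle\le3K$. Lemma 2 gives $h(q)-h(x,0)\ge Ys-C\epsilon\Lambda$. Hence, by Lemma 1,
$$S_{pq}\le\big(27NK^3s^{-2}-\sigma s\big)_++C\epsilon\Lambda .$$
The first term vanishes for $s\ge s_*:=3K(N/\sigma)^{1/3}$.

The function $S_{pq}(-\kappa^2)$ is even and subharmonic in the whole $\kappa$-plane. Apply (7) to discs of radius $K$ with centers in $|\kappa|\le K$. The mean of $\Lambda$ over such a disc is at most $C\log2K$. So for $|\kappa|\le K$,
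$$S_{pq}^{1/3}\le\frac CK\int_0^{s_*}N^{1/3}Ks^{-2/3}ds+C(\epsilon\log2K)^{1/3}.$$
Thus $S_{pq}\le CNs_*+C\epsilon\log2K$. The same argument applies to $S_{qp}$ with $q=(x-Y,0)$. By Lemma 1, (16) holds with
$$\mathcal R=CKN^{4/3}\sigma^{-1/3}+C\epsilon(\Lambda+\log2K).\tag{17}$$

*Step 3: a bound on a curve near the spectrum.* For $0<c\le\delta$, put
$$\omega(\zeta)=\zeta+\frac c{1+\zeta}.$$
This function maps $\overline\Pi$ into $\Pi$. On the imaginary axis,
$$\omega(i\xi)=s(\xi)+ik(\xi),\qquad s(\xi)=\frac c{1+\xi^2},\qquad k(\xi)=\xi\,(1-s(\xi)),$$
and $k'(\xi)\ge1/2$.

Split $\mathbb R$ into $J_2=\{|\xi|\le1\}$ and $J_K=\{K/4<|\xi|\le K/2\}$ for $K=4,8,\dots$. On $J_K$ we have $|\omega|\le K$ and $\Lambda\le C\log(K/c)$, and $s(\xi)$ is comparable to $cK^{-2}$.

On $J_K$ we use (16) and (17) with $\sigma=\delta^{-3/4}NK$. Together with Lemma 2, they give
$$|D(\omega(i\xi))|\le f(\xi)+C\epsilon\log(K/c),\tag{18}$$
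where
$$f=2Ys+P\nu_{[x-Y,x]}+P\nu_{[x,x+Y]}+C\delta^{1/4}NK^{2/3}.$$

We claim that for every $r\in\mathbb R$,
$$\int_{J_K}\frac{s(\xi)\,d\xi}{s(\xi)^2+(k(\xi)-r)^2}\le C\,\frac{1+r^2}{K^2}.$$
The integral is always at most $C$, which suffices if $K=2$ or $|r|\ge K/16$. In the remaining case $|k(\xi)-r|\ge K/16$, and the integral is at most $CK^{-3}$. This proves the claim.

By Lemma 2, each term $P\nu$ therefore contributes at most $C\delta YK^{-2}$ to $\int_{J_K}f$. The term $2Ys$ contributes at most $C\delta Y/K$. Since $Y=48tK^2+\delta^{-3/4}NK$, we obtain
$$\int_{J_K}f\,d\xi\le C\,(t+\delta^{1/4}N)\,K^{5/3}.\tag{19}$$

*Step 4: the Poisson formula.* The function $D\circ\omega$ is harmonic near $\overline\Pi$. It grows at most polynomially, because $N<\infty$ and $\operatorname{Re}\omega(\zeta)\ge c|1+\zeta|^{-2}$. By (18) and (19), its boundary values are integrable against $d\xi/(1+\xi^2)$.

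By reflection and Liouville's theorem, $D\circ\omega$ differs from the Poisson integral of its boundary values by a harmonic polynomial that vanishes on the imaginary axis. This polynomial is even in $\operatorname{Im}\zeta$, so it is a real combination of the functions $\operatorname{Re}\zeta^{2j+1}$. By Step 1 it is $o(\zeta)$ as $\zeta\to+\infty$. Hence it is zero.

Given $\kappa\in\Pi$, take $c=\min(\delta,s/2)$. By Rouché's theorem, $\kappa=\omega(\zeta_0)$ for some $\zeta_0$ with $|\zeta_0-\kappa|<c$. The Poisson kernel at $\zeta_0$ is at most $C/s$ everywhere. On $J_K$ with $K\ge16\langle\kappa\rangle$ it is at most $Cs/K^2$.

The Poisson integral of the logarithmic term in (18) is at most $C\epsilon\log(2\langle\kappa\rangle/c)$. Summing (19) over $K$, we find
$$|D(\kappa)|\le C\big(t+\delta^{1/4}N+\epsilon\log(1/\delta)\big)\,\langle\kappa\rangle^{5/3}/s.\tag{20}$$

Since $\langle\kappa\rangle^{5/3}/s\le\langle\kappa\rangle^3/s^2$, it follows that
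$$N\le C\big(t+\epsilon\log(1/\delta)\big)+C\delta^{1/4}N,$$
with $C$ independent of $\delta$. Fix $\delta$ so that $C\delta^{1/4}\le1/2$. As $N$ is finite, $N\le C(t+\epsilon)$. Now (20) and (17) give the theorem. Q.E.D.

## 5. Zero Dispersion KdV with Arbitrary Bounded Initial Data

### 5.1 The Main Theorem

**Theorem 4 (Zero dispersion limit).** Let $u_0\in L^\infty(\mathbb R)$ be real. Then $\mathcal P(x,t)$ has a unique solution for all $x\in\mathbb R$ and $t\ge0$.

Let $u^\epsilon$ be any family of admissible solutions on $\mathbb R\times[0,T]$ whose initial values satisfy
$$\sup_\epsilon\|u_0^\epsilon\|_\infty<\infty,\qquad u_0^\epsilon\to u_0\ \text{ in }L^1_{\rm loc}(\mathbb R).\tag{21}$$
Then, for every $R>0$,
$$u^\epsilon\to\bar u\quad\text{in }L^1\big(0,T;H^{-1}(-R,R)\big).$$
Here $\bar u$ is given by (12), with $a=\operatorname{ess\,inf}u_0$ and $b=\operatorname{ess\,sup}u_0$. In particular, the domain of dependence of the limit is $I(x,t)$.

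Such families exist for every $u_0$: mollify the datum and cut it off at any distance $R(\epsilon)\to\infty$. If $u_0$ itself has admissible solutions, one may take $u_0^\epsilon=u_0$.

By (2), it suffices to prove the theorem when $0\le u_0^\epsilon\le\delta$. We may also assume $\epsilon\le1$. From now on, constants may depend on $R$, $T$ and the points considered, but not on $\epsilon$.

### 5.2 Convergence of the Phase

We first take $t=0$. Let $\kappa>0$, and let $m$ be a smooth function with values in $[\kappa,\sqrt{\kappa^2+\delta}\,]$. By (b),
$$\mp\epsilon(M_\pm-m)'+(M_\pm+m)(M_\pm-m)=u_0^\epsilon+\kappa^2-m^2\pm\epsilon m'.$$
Multiplying by the sign of $M_\pm-m$ and integrating, we get
$$2\kappa\|M_\pm-m\|_{L^1(-R,R)}\le\|u_0^\epsilon+\kappa^2-m^2\|_{L^1(-R,R)}+O(\epsilon).$$
Let $m$ approximate $\sqrt{u_0+\kappa^2}$. It follows that $\rho^\epsilon(\cdot,0)\to\sqrt{u_0+\kappa^2}$ in $L^1_{\rm loc}$. By (5), (b) and Vitali's theorem,
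$$h^\epsilon(y,0)\to\tau_y\quad\text{locally uniformly in }\Pi,\ \text{for every }y.$$

Now fix $(x,t)$. By (15), every sequence $\epsilon\to0$ has a subsequence along which $h^\epsilon(x,t)$ converges locally uniformly in $\Pi$ to a harmonic function $H$. We show that $H$ solves $\mathcal P(x,t)$.

*Subharmonicity.* Let $p=(x,t)$ and $q=(y,0)$. By (15) and Lemmas 1 and 2, the functions $S^\epsilon_{pq}$ and $S^\epsilon_{qp}$ are $O(1/s)$ on bounded sets, uniformly in $\epsilon$. By (7) they are locally uniformly bounded in $\mathbb C$. They converge a.e. to $(H-\tau_y)_+$ and $(H-\tau_y)_-$ respectively. So these limits agree off $[0,\infty)$ with nonnegative functions $S_\pm$ that are subharmonic in $\mathbb C$.

*Range.* For $E\ge0$, let $\underline H(E)$ and $\overline H(E)$ be the lower and upper limits of $H$ at $E$. In (16), let first $\epsilon\to0$, then $\lambda\to E$, and then $\sigma\to\infty$. The second step shows that both limits are finite, and the third gives
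$$\inf_y\tau_y(E)\le\underline H(E)\le\overline H(E)\le\sup_y\tau_y(E).\tag{22}$$

*Continuity.* Suppose $\underline H(E)<\overline H(E)$. By (22), some $\tau_y(E)$ lies strictly between these numbers. For this $y$, upper semicontinuity gives $S_+(E)>0$ and $S_-(E)>0$.

If $S\ge0$ is subharmonic and $S(E)>0$, then the set $\{S>0\}$ has density one at $E$. Indeed, the mean of $S$ over a small disc is at least $S(E)$, while its supremum there is $S(E)+o(1)$. But $\{S_+>0\}$ and $\{S_->0\}$ are disjoint up to a null set, a contradiction.

Hence $H$ extends continuously to $\mathbb C$ and satisfies (P1) and (P2).

*Behavior at infinity.* The function $D=H-\tau_x+4t\operatorname{Re}\kappa^3$ is harmonic off $[0,\infty)$, and it vanishes on $[\delta,\infty)$ by (22). So $|D|$ is subharmonic for $|\lambda|>1$. Apply (7) to discs of radius $|\kappa|/2$ and use the limit of (15). This gives $D=O(|\kappa|^{2/3})$, and (P3) follows.

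Thus $\mathcal P(x,t)$ is solvable. By Theorem 1(i), the whole family $h^\epsilon(x,t)$ converges to $H(x,t)$, at every point $(x,t)$.

### 5.3 Convergence of the Solution

We have no bound for $u^\epsilon$ in $L^2_{\rm loc}$, so we recover it from the phase by means of a positive flux. For real $\kappa\ge1$, put
$$z_\kappa=h^\epsilon-\kappa x+4t\kappa^3,\qquad\text{so that}\qquad\partial_xz_\kappa=\rho-\kappa .$$
By (15) and (b), $|z_\kappa|\le C\kappa^{2/3}$ on bounded sets of $(x,t)$.

The Riccati equations are equivalent to
$$u+\kappa^2=\rho^2+\beta^2+\epsilon\beta_x,\qquad\epsilon\rho_x=-2\rho\beta .$$
The first of these can be written as
$$u-2\kappa\,\partial_xz_\kappa=(\rho-\kappa)^2+\beta^2+\epsilon\beta_x.\tag{23}$$
The second implies $2\epsilon\rho\beta_x=4\rho\beta^2-\epsilon^2\rho_{xx}$. Substituting both into $\partial_th^\epsilon=(2u-4\kappa^2)\rho$, we obtain
$$\partial_tz_\kappa+\epsilon^2\partial_x^3z_\kappa=j_\kappa:=2(\rho-\kappa)^2(\rho+2\kappa)+6\rho\beta^2\ge0 .$$
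Multiply by a nonnegative cutoff function of $x$ and integrate. This gives
$$\int_0^T\!\!\int_{-R}^Rj_\kappa\,dx\,dt\le C\kappa^{2/3}.\tag{24}$$

We now display the dependence on $\kappa$ by a subscript and claim that, at every point,
$$(\rho_\kappa-\kappa)^2+\beta_\kappa^2\le C\sum_{l\ge0}\frac{j_{2^l\kappa}}{2^l\kappa}.\tag{25}$$
The first term on the left is at most $j_\kappa/(4\kappa)$.

For the second, let $K$ be the first of $\kappa,2\kappa,4\kappa,\dots$ with $\rho_K\ge K/2$. It exists by (c). Then $\beta_K^2\le j_K/(3K)$, which proves (25) if $K=\kappa$.

If $K>\kappa$, then $\rho_{K/2}<K/4$, and so $j_{K/2}\ge K^3/8$. Since $M_\pm=\rho\mp\beta$ both increase with $\kappa$, we have $|\beta_K-\beta_\kappa|\le\rho_K-\rho_\kappa\le\rho_K$. Finally,
$$\rho_K^2\le2(\rho_K-K)^2+2K^2\le\frac{j_K}{2K}+\frac{16\,j_{K/2}}K .$$
This proves (25).

Let $\|\cdot\|$ be the norm of $L^1(0,T;H^{-1}(-R,R))$. Since $L^1(-R,R)\subset H^{-1}(-R,R)$, relations (23)–(25) give
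$$\|u^\epsilon-2\kappa\,\partial_xz_\kappa\|\le C\kappa^{-1/3}+C\epsilon .$$
For fixed $\kappa$, Sec. 5.2 shows that $z_\kappa\to H-\Phi$ pointwise and boundedly. Therefore
$$\limsup_{\epsilon\to0}\|u^\epsilon-\bar u\|\le C\kappa^{-1/3}+\big\|2\kappa(H-\Phi)-U\big\|_{L^1(0,T;L^2(-R,R))}.$$
By (10), the right side tends to zero as $\kappa\to\infty$. This completes the proof of Theorem 4. Q.E.D.

Suppose in addition that $u^\epsilon$ is bounded in $L^\infty(0,T;L^2_{\rm loc})$, as happens for a fixed period or for data bounded in $L^2(\mathbb R)$. Then (1) makes $\int\phi\,u^\epsilon dx$ equicontinuous in $t$ for each test function $\phi$. In that case $u^\epsilon(\cdot,t)\rightharpoonup\bar u(\cdot,t)$ in $L^2_{\rm loc}$ at every time.

## 6. Sharpness of the Results

**Example 1: Step Data.** Take $a=0<b$ and $t>0$. If $H(x,t;\cdot)$ vanishes on $[0,b]$, then $H=\Phi$ by Lemma 3, and so $n(E)=(x+12tE)E^{-1/2}$.

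Let $u_0=b$ for $y<0$ and $u_0=0$ for $y>0$, and suppose that $\bar u(\cdot,t)=0$ on $(x,\infty)$. By (13), $H$ vanishes on $[0,b]$ at points far to the right. By (12) and monotonicity in $x$, it also vanishes at $(x,t)$. Then (14) forces $Y\ge0$, and hence $n\ge0$ a.e. on $(0,b)$. Therefore $x\ge0$.

Now let $u_0=0$ for $y<0$ and $u_0=b$ for $y>0$, and suppose that $\bar u(\cdot,t)=0$ on $(-\infty,x)$. The same argument gives $Y\le0$ and $n\le0$ a.e. on $(0,b)$. Therefore $x\le-12bt$.

Comparison with the zero datum shows that neither endpoint of $I(x,t)$ can be moved inward. These two speeds are the edge of the rarefaction wave and the harmonic edge of the dispersive shock of [2].

**Example 2: Radiation from Infinity.** We use time reversal, as in the study of dispersive blow-up [19]. Let $w(X,T)$ solve
$$w_T-6w^2w_X+w_{XXX}=0$$
with a small nonzero datum $w_0\in C_c^\infty$. Then $v=w_X+w^2$ solves (1) with $\epsilon=1$. It has no solitons, since $-\partial^2+v=(\partial+w)(-\partial+w)\ge0$. Its mass is $m_0=\int w_0^2\,dX>0$.

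We quote two decay results, both for large $T$. Put $\eta=1+T^{-1/3}|X|$. Harrop-Griffiths [20, Theorem 1.1] proves that $|w|\le CT^{-1/3}\eta^{-1/4}$ and $|w_X|\le CT^{-2/3}\eta^{1/4}$. Hence
$$|v|\le CT^{-2/3}\eta^{1/4},\tag{26}$$
which is $O(T^{-1/2})$ for $|X|\le T$. For solitonless Schwartz data, the asymptotics of Grunert and Teschl [21] in the regions $X\ge T$ and $X\le-T$ give $v=O(T^{-1/2})$ there as well.

Now define a solution of (1) by
$$u^\epsilon(x,t)=\epsilon^{-2}\,v\big(-\epsilon^{-2}x,\ \epsilon^{-4}(1-t)\big).$$
Its initial values are uniformly bounded, because $\|v(\cdot,T)\|_\infty\le CT^{-1/2}$. By (26),
$$|u_0^\epsilon(x)|\le C\epsilon^{1/2}(1+|x|)^{1/4}.$$
So (21) holds with $u_0=0$, and $\bar u=0$. Nevertheless, $u^\epsilon(\cdot,1)$ converges to $m_0$ times the Dirac mass at the origin.

Furthermore, for a test function $\phi$,
$$\int_0^1\!\!\int\big(\epsilon^2\phi'''u^\epsilon-3\phi'(u^\epsilon)^2\big)dx\,dt=\int\phi\,\big(u^\epsilon(\cdot,1)-u_0^\epsilon\big)dx\;\longrightarrow\; m_0\,\phi(0).$$
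Hence $(u^\epsilon)^2$ does not tend to zero in $L^1_{\rm loc}(\mathbb R\times[0,1])$, although the zero solution has the same limiting datum.

Thus under (21) the limit of $u$ is always local, while the limit of $u^2$ need not be, and the integration in time in Theorem 4 cannot be dropped. We do not know whether convergence holds at every time for all data that are bounded in $C^1$ uniformly in $\epsilon$.

## Appendix 1: Proof of the Subharmonicity Lemma

Let $\varphi_1,\varphi_2$ solve (4), with $(\varphi_j,\epsilon\partial_x\varphi_j)$ equal at $q$ to $(1,0)$ and $(0,1)$ respectively. The vector $\varphi=(\varphi_1(p),\varphi_2(p))^{\mathsf T}$ is entire in $\lambda$ and real on the real axis. We have
$$\psi_\pm(p)=\psi_\pm(q)\,\big(\varphi_1(p)\mp M_\pm(q)\varphi_2(p)\big).$$

The Weyl matrix at $q$ is
$$\mathcal M=g\begin{pmatrix}1&\beta\\ \beta&-M_-M_+\end{pmatrix}.$$
It is a Herglotz matrix whose measure $d\Omega\ge0$ is supported in $[0,\infty)$ [17]. With $e=(1,0)^{\mathsf T}$,
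$$g(p)=\varphi^{\mathsf T}\mathcal M\varphi,\qquad g(q)=e^{\mathsf T}\mathcal Me,\qquad F:=\psi_-(p)\psi_+(q)=\varphi^{\mathsf T}\mathcal Me+\tfrac12\varphi_2(p).$$

For entire vectors $v_1,v_2$ and any $E_0>0$, the difference
$$v_1^{\mathsf T}\mathcal Mv_2-\int_{[0,E_0]}\frac{v_1(E)^{\mathsf T}d\Omega(E)\,v_2(E)}{E-\lambda}$$
is holomorphic off $[E_0,\infty)$, because difference quotients of entire functions are entire. Hence $d\mu_p=\varphi^{\mathsf T}d\Omega\,\varphi$ and $d\mu_q=e^{\mathsf T}d\Omega\,e$.

Put $d\mu_{pq}=\varphi^{\mathsf T}d\Omega\,e$ and $\gamma=\sqrt{g(p,1)g(q,1)}$. By the Cauchy–Schwarz inequality,
$$\int\frac{|d\mu_{pq}|}{E+1}\le\gamma .$$
Since $|E+\kappa^2|\ge s^2$, we have $(E+1)/|E+\kappa^2|\le2e^{2\Lambda}$. So the integral $G=\int(E-\lambda)^{-1}d\mu_{pq}$ converges, and $|G|\le2\gamma e^{2\Lambda}$. By the preceding paragraph, $F-G$ is entire.

Define $S_{pq}=\epsilon\log^+|(F-G)/\gamma|$. This function is nonnegative and subharmonic, and
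$$\big|S_{pq}-\epsilon\log^+|F/\gamma|\big|\le C\epsilon\Lambda .$$
By (5) and (6), $\epsilon\log|F/\gamma|$ differs from $h(p)-h(q)$ by at most $2\epsilon\Lambda$. Q.E.D.

The normalization by $\gamma$ is what makes the constant independent of the size of $u$ at time $t$.

## Appendix 2: Proof of the Initial Line Lemma

For a measurable potential $V$ with $0\le V\le1$, facts (a) and (b) give $|\log|g_V(y,\kappa)||\le C\Lambda$. Put $G_V=\psi_-(y_1)\psi_+(y_2)$. Then
$$G_V=g_V(y_1)\frac{\psi_+(y_2)}{\psi_+(y_1)}=g_V(y_2)\frac{\psi_-(y_1)}{\psi_-(y_2)}.$$
The first quotient does not depend on $V$ to the left of $y_1$, and the second does not depend on $V$ to the right of $y_2$. Replace $u_0$ by zero first on the left of $I$ and then on its right. This changes $\log|G_V|$ by at most $C\Lambda$.

For $V=u_0\mathbf 1_I$ we have
$$G_V=\frac{\mathsf T(\kappa)}{2\kappa}\,e^{-\kappa|I|/\epsilon},$$
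where $\mathsf T$ is the transmission coefficient. By (6),
$$\big|h(y_2,0)-h(y_1,0)-|I|s+\epsilon\log|\mathsf T|\big|\le C\epsilon\Lambda .$$

For a bounded compactly supported potential without bound states, scattering theory gives
$$-\epsilon\log|\mathsf T|=P\nu_I,\qquad d\nu_I(r)=-\epsilon\log|\mathsf T(ir)|\,dr\ge0 .$$
The first two Zakharov–Faddeev trace formulas [22], after the rescaling $x\mapsto x/\epsilon$, read
$$\int d\nu_I=\frac\pi2\int_Iu_0\,dy,\qquad\int r^2\,d\nu_I=\frac\pi8\int_Iu_0^2\,dy .$$
By (3), their sum is at most $C\delta|I|$. Q.E.D.
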